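\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\dm}{{\partial M}}
\newcommand{\Mbar}{\overline M}
\newcommand{\Mt}{\widetilde M}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tf}{\operatorname{tf}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\renewcommand{\theenumi}{\alph{enumi}}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Generic Nondegeneracy of Einstein Metrics]
{Generic Nondegeneracy of Einstein Metrics on Conformally Compact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee proved that Einstein fillings exist for all conformal structures near the
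conformal infinity of a nondegenerate conformally compact Einstein metric. We
show that every conformally compact Einstein metric with smooth conformal
infinity lies on a real-analytic curve of such metrics whose other members are
all nondegenerate. Nothing is assumed about curvature, Yamabe invariant or
topology. It follows that the fillable conformal structures lie in the closure
of their interior. The proof computes the second variation of a zero eigenvalue
along deformations concentrated at a boundary point.
\end{abstract}
\maketitle

\section{Introduction}

The work of Fefferman and Graham \cite{FG1} on conformal invariants led to a
Dirichlet problem at infinity for the Einstein equation. Let $M$ be the interior
of a compact connected $(n+1)$-manifold $\Mbar$ with nonempty boundary, $n\ge3$,
and let $\rho$ be a defining function for $\dm$. A metric $g$ on $M$ is
\emph{conformally compact of class $C^{l,\beta}$} if $\rho^2g$ extends to a
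$C^{l,\beta}$ metric on $\Mbar$. The conformal class of
$\hat g=\rho^2g|_{T\dm}$ is its \emph{conformal infinity}. We call $g$
\emph{Poincar\'e--Einstein} if it is conformally compact of class $C^2$ and
$Rc_g=-ng$, and we then say that $g$ \emph{fills} every metric conformal to
$\hat g$. The problem is to decide which boundary metrics can be filled.

Graham and Lee \cite{GL} filled all metrics near the round one on the sphere.
The general perturbation theorem is due to Lee \cite{Lee} and, with less
boundary regularity, to Biquard \cite{B1}. Let
\[
L=\Delta_{\mathrm L}+2n=\nabla^*\nabla-2\mathring{Rm}
\]
act on symmetric $2$-tensors, let $K=K(g)$ be its $L^2$ kernel, and call $g$
\emph{nondegenerate} if $K=0$. Theorem A of \cite{Lee} says that if a
nondegenerate Poincar\'e--Einstein metric $h$ is of class $C^{l,\beta}$, with
$2\le l\le n-1$ and $0<\beta<1$, then every metric $C^{l,\beta}$-close to
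$\hat h$ has a filling of class $C^{l,\beta}$. It also shows that $h$ is
nondegenerate if its curvature is nonpositive, or if its conformal infinity has
nonnegative Yamabe invariant and its curvature is at most $(n^2-8n)/(8n-8)$.

Nondegeneracy has since been verified under a chiral curvature inequality in
dimension four \cite{Fine}, and for ranges of Kottler metrics
\cite{CDK,Klinger}. It can fail, as it does for the Schwarzschild--anti-de
Sitter metric of critical mass. Bahuaud and Lee \cite{BL} lowered the regularity
of the data near the round sphere. On the four-ball there are now global
existence results for Yamabe-positive classes; see \cite{MWYZ}.

Near a degenerate metric on a general manifold, the main result is due to
Anderson \cite{A1,A2}. If $\pi_1(M,\dm)=0$, the moduli space is an
infinite-dimensional manifold, and the map to conformal infinities is Fredholm
of index zero, with the nondegenerate metrics as its regular points. The
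Sard--Smale theorem then supplies regular \emph{values}, but these need not be
attained. It leaves open the possibility that a whole component consists of
degenerate metrics, and that the fillable metrics form a set with empty
interior. Our purpose is to exclude this.

We use the following normal form \cite[Theorem A]{CDLS}. Suppose that $g$ is
Poincar\'e--Einstein and fills a smooth metric $\hat g$. After pulling back by a
diffeomorphism of $M$ that is $C^{1,3/4}$ on $\Mbar$ and fixes $\dm$, we have
\begin{equation}\label{eq:normal}
g=\rho^{-2}(d\rho^2+g_\rho)
\end{equation}
on a collar. Here $g_\rho$ is a family of metrics on $\dm$, equal to $\hat g$ at
$\rho=0$, that is a smooth function of $(x,\rho,\rho^n\log\rho)$.

\begin{bigtheorem}\label{thm:main}
Let $h$ be any Poincar\'e--Einstein metric on $M$ with smooth conformal
infinity, written in normal form, and let $0<\beta<1$. There are
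Poincar\'e--Einstein metrics $g_s$ on $M$, $|s|<s_0$, with $g_0=h$ and the
following properties.
\begin{enumerate}
\item The curve $\rho^2g_s$ is real-analytic in $C^{n-1,\beta}(\Mbar)$, and the
boundary metrics $\hat g_s$ lie in a finite-dimensional space of smooth tensors.
\item For $s\ne0$, the metric $g_s$ is nondegenerate.
\item For $s\neq0$ and $2\le l\le n-1$, every metric sufficiently
$C^{l,\beta}$-close to $\hat g_s$ has a filling on $M$ of class $C^{l,\beta}$.
\end{enumerate}
\end{bigtheorem}

\begin{bigcorollary}\label{cor:open}
The set of smooth metrics on $\dm$ that have a filling on $M$ is contained in
the closure of its interior, in the $C^\infty$ topology. In particular, if $M$
carries one Poincar\'e--Einstein metric with smooth conformal infinity, then a
nonempty open set of boundary metrics can be filled on $M$.
\end{bigcorollary}

To avoid a topological hypothesis we need a global unique continuation theorem.
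Every $\kappa\in K$ has a leading term $\rho^{n-2}\hat\kappa$, where $\hat\kappa$
is a trace-free tensor on $\dm$ (Lemma \ref{lem:expansion}).

\begin{bigtheorem}\label{thm:uc}
For every Poincar\'e--Einstein metric in normal form, the map
$\kappa\mapsto\hat\kappa$ is injective on $K$.
\end{bigtheorem}

When $\pi_1(M,\dm)=0$, this follows from Biquard's local theorem \cite{B2} by
analytic continuation, and it underlies Anderson's manifold theorem. Anderson
suggested in \cite{A1} that the condition on $\pi_1$ might be unnecessary. We
remove it with a maximum principle for Killing fields, which is a Riemannian
relative of the connectedness theorems in \cite{WY,GSWW}.

Theorem \ref{thm:main} has two limitations. First, it requires the conformal
infinity of $h$ to be smooth, whereas Lee allows $C^{l,\beta}$. Second, (c) makes
no claim at $s=0$. If $0\ne\kappa\in K(h)$, then Theorem \ref{thm:uc} and Lemma
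\ref{lem:green} show that the Dirichlet problem with data $\hat h+s\hat\kappa$ is
obstructed at $h$ to first order. We do not decide whether such data have other
fillings. Anderson states that (c) fails at $s=0$ for the critical
Schwarzschild--anti-de Sitter metric \cite[Prop.~7.2]{A1}. His argument extends
boundary symmetries to the interior, a step on which one should now consult
\cite{Delay}, and we do not use it.

The closest result that we know is for a different boundary problem. An and
Huang \cite{AH} show that on compact three-manifolds with boundary, the map from
Einstein metrics to Anderson's boundary data is generically a local
diffeomorphism.

If Theorem \ref{thm:main} were false, the kernel would have constant positive
dimension near some metric. The second variation of the zero eigenvalue would
then vanish along all Einstein deformations. For a deformation concentrated at
scale $\eps$ near a point $x_0\in\dm$, this variation is, to leading order,
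$\eps^{2n}$ times a quadratic expression in $\hat\kappa(x_0)$. We show that these
expressions cannot all vanish unless $\hat\kappa(x_0)=0$. The computation is of
the kind used in physics for high-frequency expansions on black brane
backgrounds.

Section \ref{sec:asy} collects the linear theory, and Section \ref{sec:uc} proves
Theorem \ref{thm:uc}. Section \ref{sec:hyp} contains the model computation on
hyperbolic space, which Section \ref{sec:persist} transfers to $M$. Theorem
\ref{thm:main} and Corollary \ref{cor:open} are proved in Section \ref{sec:ein}.

\section{Boundary Asymptotics}\label{sec:asy}

In this section and the next, $g$ is a Poincar\'e--Einstein metric in the form
\eqref{eq:normal}. Put $\vt=\rho\partial_\rho$. We use the weighted spaces
$C^{k,\beta}_\sigma=\rho^\sigma C^{k,\beta}$ and
$H^{k,p}_\sigma=\rho^\sigma H^{k,p}$ of \cite{Lee}, defined intrinsically by $g$,
and we write $C^\infty_\sigma=\bigcap_kC^{k,\beta}_\sigma$. Let
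$\A^\sigma\subset C^\infty_\sigma$ consist of the tensors whose components in the
coframe $(d\rho/\rho,dx^i/\rho)$ remain $O(\rho^\sigma)$ under repeated
application of $\vt$ and $\partial_{x^i}$. A tensor is \emph{tangential} if it is
annihilated by $\partial_\rho$. Tensors on $\dm$ are regarded as tangential
tensors on the collar, and $\chi$ is a cutoff function equal to $1$ near $\dm$.
The $L^2$ pairing is written $(\cdot,\cdot)$.

Let $E(g)=Rc_g+ng$, with derivatives $E'$ and $E''$. Put
$Tu=u-\frac12(\tr u)g$, and let $B=\delta T$ be the Bianchi operator. We have the
standard identities (see \cite{B1})
\begin{equation}\label{eq:ids}
\begin{gathered}
E'=\tfrac12L-\delta^*B,\qquad BE'=0,\qquad E'\delta^*=0,\qquad
2B\delta^*=\nabla^*\nabla+n,\\
BL=(\nabla^*\nabla+n)B,\qquad \tr L=(\nabla^*\nabla+2n)\tr.
\end{gathered}
\end{equation}
Differentiating $B_gE(g)=0$ twice gives $BE''(u,v)=0$ whenever $E'u=E'v=0$.

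We need the following facts from
\cite[Theorem C, Propositions D, E, 6.5, Theorem 6.6]{Lee}. Interior estimates
extend them to all $k$, because all covariant derivatives of the curvature are
bounded.
\begin{itemize}
\item[(F1)] The maps $L\colon C^{k+2,\beta}_\sigma\to C^{k,\beta}_\sigma$, for
$0<\sigma<n$, and $L\colon H^{k+2,p}_\sigma\to H^{k,p}_\sigma$, for $1<p<\infty$
and $0<\sigma+n/p<n$, are Fredholm with kernel $K$ and range $K^\perp$. A single
operator $G$, bounded in the reverse direction in each case, satisfies
$LG=GL=1-\Pi$, where $\Pi$ is the $L^2$ projection onto $K$.
\item[(F2)] If $\sigma,\sigma'\in(0,n)$, $z\in C^\infty_{\sigma'}$ and
$Lz\in C^\infty_\sigma$, then $z\in C^\infty_\sigma$.
\item[(F3)] For $0<\sigma<n$, the operators $\nabla^*\nabla+n$ on $1$-forms and
$\nabla^*\nabla$, $\nabla^*\nabla+2n$ on functions are isomorphisms
$C^{k+2,\beta}_\sigma\to C^{k,\beta}_\sigma$.
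\end{itemize}
By \eqref{eq:ids}, each $\kappa\in K$ therefore satisfies $\tr\kappa=0$,
$B\kappa=0$ and $E'\kappa=0$. In the same way, for $f\in C^\infty_\sigma$ with
$0<\sigma<n$,
\begin{equation}\label{eq:solve}
Bf=0\ \text{ and }\ f\perp K\quad\Longrightarrow\quad
BGf=0\ \text{ and }\ E'(2Gf)=f.
\end{equation}

\begin{lemma}\label{lem:expansion}
Suppose $z\in C^\infty_\sigma$ for some $\sigma>0$, and $Lz\in\A^{2n}$. Then
$z\in\chi\rho^{n-2}\hat z+\A^{n+1/2}$ for a smooth trace-free tensor $\hat z$ on
$\dm$.
\end{lemma}

\begin{proof}
By (F2), $z\in C^\infty_\sigma$ for every $\sigma\in(1,n)$. Let $V$ be $\chi$
times a vector field on $\dm$. Then $\mathcal L_Vz\in C^\infty_{\sigma-1}$. The
commutator $[L,\mathcal L_V]$ is a polynomial in $\vt$ and $\rho\partial_x$ with
coefficients in $\A^0$, so $L\mathcal L_Vz\in C^\infty_\sigma$. By (F2),
$\mathcal L_Vz\in C^\infty_\sigma$, and induction gives $z\in\A^\sigma$.

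Up to terms mapping $\A^\sigma$ to $\A^{\sigma+1}$, the operator $L$ acts on
components as $-\vt^2+n\vt+c$. Here $c=0$ on trace-free tangential tensors,
$c=n+1$ on mixed components, and $c=2n$ on the remaining two components
\cite[\S2]{GL}. The only indicial root in $(0,n+1)$ is $n$, and it belongs to
$c=0$. Take $\sigma=n-\frac12$ and integrate these ordinary differential
equations.
\end{proof}

For tangential $z=\rho^{-2}\bar z$, the normal component of $E'z$ and the
trace-free part of its tangential component are
\begin{equation}\label{eq:radial}
2(E'z)(\vt,\vt)\equiv-\vt(\vt-2)\tr_{\hat g}\bar z,\qquad
2\rho^2\tf_{\hat g}(E'z)^{\tan}\equiv-\vt(\vt-n)\tf_{\hat g}\bar z,
\end{equation}
again up to terms that gain a power of $\rho$. These formulas are exact for
$x$-independent tensors on the hyperbolic half-space.

\begin{lemma}\label{lem:radial}
If $z\in\A^{n+1/2}$, there is a $1$-form $X\in\A^{n+1/2}$ such that $z-\delta^*X$
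is tangential near $\dm$. Suppose also that $E'z\in\rho^{2n}f+\A^{2n+1/2}$ near
$\dm$, where the components of $f$ in the above coframe are smooth and
independent of $\rho$. Then $z-\delta^*X\in\chi\rho^{2n-2}z_{2n}+\A^{2n+1/2}$ for
a smooth tensor $z_{2n}$ on $\dm$.
\end{lemma}

\begin{proof}
If $X$ is dual to $X^0\vt+X^j\partial_j$, the equations to be solved are
\[
\vt X^0=z(\vt,\vt),\qquad
\partial_iX^0+\rho^{-2}(g_\rho)_{ij}\vt X^j=2z(\vt,\partial_i).
\]
Integrate them from $\rho=0$ and cut off. Now apply \eqref{eq:radial} to
$z-\delta^*X$. The roots $0$, $2$, $n$ all lie below $n+\frac12$, so each
integration from $\rho=0$ improves the order by one, until the term
$\rho^{2n}f$ is reached.
\end{proof}

A tensor $u\in C^\infty_0$ has \emph{boundary value} $\hat q$, a smooth tensor on
$\dm$, if $|u-\rho^{-2}\hat q|=O(\rho^{3/4})$. By interpolation,
$u-\chi\rho^{-2}\hat q$ is then in $C^\infty_{1/2}$. Every metric of the form
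\eqref{eq:normal} has $|E|=O(\rho)$, so $E'(\chi\rho^{-2}\hat q)\in\A^1$. An
\emph{infinitesimal deformation} is a solution of $E'u=0$ that has a boundary
value.

\begin{lemma}\label{lem:green}
Let $u$ have boundary value $\hat q$, and let $z$ be as in Lemma
\ref{lem:expansion}, with $Bz=0$. Then
\[
(TE'u,z)-(u,TE'z)=-\frac n2\int_\dm\langle\hat q,\hat z\rangle\,dV_{\hat g}.
\]
Every smooth $\hat q$ that is orthogonal to $\{\hat\kappa:\kappa\in K\}$ is the
boundary value of an infinitesimal deformation.
\end{lemma}

\begin{proof}
Write $TE'=\frac12TL-B^*B$ and integrate by parts over $\{\rho>\eps\}$, whose
boundary has area $O(\eps^{-n})$. The boundary terms from $B^*B$ contain either
$Bz=0$ or $(Tz)(\vt,\cdot)=O(\rho^{n+1/2})$, so they tend to zero. What remains is
\[
\frac12\int_{\rho=\eps}\langle\nabla_\vt u,Tz\rangle-\langle u,\nabla_\vt Tz\rangle .
\]
Since $\nabla_\vt u=o(1)$ and $\nabla_\vt Tz=n\rho^{n-2}\hat z+o(\rho^n)$ in norm,
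this has the stated limit. For the last assertion, put
$u=\chi\rho^{-2}\hat q$. The formula shows that $E'u\perp K$, so $u-2GE'u$ is the
required deformation by \eqref{eq:solve}.
\end{proof}

\section{Unique Continuation}\label{sec:uc}

A kernel element with $\hat\kappa=0$ is pure gauge near $\dm$. The difficulty is
that the gauge vector field may have monodromy, and we control this by studying
Killing fields on the universal cover $\Mt$.

Let $\Gamma$ be the deck group, $\I$ the isometry group of $\Mt$, and $\I_0$ its
identity component. Put $\Gamma_0=\Gamma\cap\I_0$, and let $\mathfrak z$ be the
space of $\Gamma_0$-invariant Killing fields. An \emph{end} is a component of the
preimage of a fixed collar of $\dm$. We identify tensors on $M$ with their lifts,
and vectors with $1$-forms. In this section $\Delta=-\nabla^*\nabla$.

\begin{lemma}\label{lem:groups}
Suppose $g$ does not have constant curvature.
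\begin{enumerate}
\item There is a constant $C$ such that $\rho(aq)\le C\rho(q)$ for all $a\in\I$
and $q\in\Mt$. If $\rho(q)$ is small, the orbit $\I_0q$ lies in a single end. In
particular, $\Gamma_0$ preserves each end.
\item If $\mathfrak z\ne0$, then for some $k\ge1$ there is a nonempty compact
$\Gamma$-invariant set $\Omega\subset\Lambda^k\mathfrak z$ with the following
property. Each $\omega\in\Omega$ is a product $Y_1\wedge\dots\wedge Y_k$ of
commuting Killing fields, is not identically zero as a tensor field, and
satisfies $|\omega|^{1/k}\le C\rho^{-3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $p\in\Mt$ where the Weyl tensor is nonzero. The norm of the Weyl tensor is
$\I$-invariant and tends to zero with $\rho$, so $\I p$ lies over a compact subset
of $M$. The $\I$-invariant function $\operatorname{dist}(\cdot,\I p)$ therefore
differs from $-\log\rho$ by a bounded amount. As $\I_0q$ is connected, (a)
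follows.

Since $\I$ acts properly, $\Gamma\backslash\I$ is compact, and so is its open and
closed subset $\Gamma_0\backslash\I_0$. Let $Z$ be the identity component of the
isometry group of $\Gamma_0\backslash\Mt$; its Lie algebra is $\mathfrak z$. The
$Z$-orbit of the image of $p$ lies in the compact set $\Gamma_0\backslash\I_0p$.
Hence $Z$ is compact. The group $\Gamma$ normalizes $\Gamma_0$, so it acts on $Z$
by automorphisms.

Let $Y_1,\dots,Y_k$ be a basis for the Lie algebra of a maximal torus of $Z$, and
put $\Omega=\pm\operatorname{Ad}(Z)(Y_1\wedge\dots\wedge Y_k)$. Maximal tori are
conjugate, and an automorphism of a torus has determinant $\pm1$. So $\Omega$ is
$\Gamma$-invariant. An effective torus action is free on a dense set, so no
element of $\Omega$ vanishes identically.

Up to a deck transformation, any point is reached from $p$ along the lift of a
minimizing geodesic of $M$. Along such geodesics $\rho$ is comparable to
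$e^{-t}$, and the sectional curvatures tend uniformly to $-1$. Killing fields
restrict to Jacobi fields, so those in a bounded subset of $\mathfrak z$ are
$O(e^{3t/2})$. This gives the last estimate.
\end{proof}

\begin{lemma}\label{lem:oneend}
If $g$ does not have constant curvature and $\mathfrak z\ne0$, then $\Mt$ has only
one end.
\end{lemma}

\begin{proof}
Suppose there are at least two ends, and let $N$ be one of them. Let $\chi_N$
equal $\chi$ on $N$ and zero elsewhere. By (F3) and the maximum principle, there
is a positive function $b=O(\rho^2)$ on $M$ with $\Delta b=-\rho^2$. Solving
Dirichlet problems on an exhaustion of $\Mt$, with a multiple of $b$ as barrier,
gives a harmonic function $\psi$ with $|\psi-\chi_N|\le C\rho^2$. It is
nonconstant, and $|d\psi|\le C\rho^2$ by interior estimates.

For $a\in\I_0$, Lemma \ref{lem:groups}(a) shows that the harmonic function
$\psi\circ a-\psi$ is $O(\rho^2)$. Such a function vanishes. Indeed, otherwise we
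could move a maximizing sequence for its absolute value into a compact set by
deck transformations, and obtain in the limit a nonzero harmonic function that is
$O(\rho^2)$ and attains an extremum. So $\psi$ is $\I_0$-invariant.

Take $\omega\in\Omega$ and put $V=|\omega|^{1/k}$ and $f=V|d\psi|$. Then
$f\le C\rho^{1/2}$, and $f\not\equiv0$ by analyticity. Replacing $(\psi,\omega)$ by
a limit of translates, we may assume that $f$ attains a positive maximum. The
bound on $f$ persists, and $\psi$ remains harmonic and $\I_0$-invariant.

We compute at a point where $f>0$. A change of basis multiplies $V$ by a
constant, so we may take the $Y_a$ orthonormal there. Put
$P_{ab}=\langle Y_a,Y_b\rangle$. Because the $Y_a$ are commuting Killing fields,
$\nabla P_{ab}=-2\nabla_{Y_a}Y_b$, and this vector is orthogonal to every $Y_c$.
Since $\nabla Y_b$ is skew, it follows that
$|\nabla Y_b|^2\ge2\sum_a|\nabla_{Y_a}Y_b|^2$. Also $\Delta Y_a=nY_a$. Thus
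\[
2k\,\Delta\log V=\Delta\log\det P
=2kn+2\sum_b|\nabla Y_b|^2-4\sum_{a,b}|\nabla_{Y_a}Y_b|^2\ge2kn.
\]
Let $\nu=\nabla\psi/|d\psi|$ and $H=\nabla^2\psi/|d\psi|$, and let $H^\perp$ be the
restriction of $H$ to $\nu^\perp$. Bochner's formula gives
\[
\Delta\log|d\psi|=-n+|H|^2-2|H(\nu,\cdot)|^2
=-n+|H^\perp|^2-(\nu\log|d\psi|)^2.
\]
Since $Y_a\psi=0$, the vectors $Y_a$ lie in $\nu^\perp$, and
\[
\nu\log V=-\frac1k\sum_a\langle\nabla_{Y_a}Y_a,\nu\rangle
=\frac1k\sum_aH(Y_a,Y_a).
\]
Hence $|\nu\log V|\le|H^\perp|$. Adding the two Laplacians, we find that on
$\{f>0\}$
\[
\Delta\log f\ge(\nu\log V-\nu\log|d\psi|)\,\nu\log f .
\]
By the strong maximum principle, $f$ is a positive constant. This contradicts
$f\le C\rho^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uc}]
If $g$ has constant curvature, then $K=0$ by \cite[Theorem A]{Lee}. Assume it does
not, and let $\kappa\in K$ have $\hat\kappa=0$. By Lemma \ref{lem:radial}, there is
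$X_0\in\A^{n+1/2}$ such that $\kappa-\delta^*X_0$ is tangential near $\dm$ and has
norm $o(\rho^n)$. Biquard's theorem \cite[Th\'eor\`eme 2]{B2} says that a solution
of $E'z=0$ with these two properties vanishes near $\dm$. So $\kappa=\delta^*X_0$
on a collar, which we use to define the ends.

Both $g$ and $\kappa$ are real-analytic in harmonic coordinates \cite{DK}. The
equation $\delta^*X=\kappa$ prolongs to the equation for a parallel section
$(X,dX,1)$ of an analytic connection. Just as for Killing fields \cite{Nomizu}, a
solution on a connected open subset of $\Mt$ therefore extends to all of $\Mt$.
So there is $X$ on $\Mt$ with $\delta^*X=\kappa$, and on each end $N$ we have
$X=X_0+Y_N$ for a globally defined Killing field $Y_N$.

For $\gamma\in\Gamma_0$, the Killing field $\gamma_*X-X$ equals $\gamma_*Y_N-Y_N$ on
$N$, hence everywhere. It does not depend on $N$, so $Y_N-Y_{N'}\in\mathfrak z$ for
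all ends $N,N'$. By Lemma \ref{lem:oneend}, either $\mathfrak z=0$ or there is only
one end. In both cases all the $Y_N$ coincide, and after subtracting this field
we have $X=X_0$ on every end. For any $\gamma\in\Gamma$, the Killing field
$\gamma_*X-X$ now vanishes on an open set, and so is zero. Thus $X$ descends to a
decaying field on $M$ with $(\nabla^*\nabla+n)X=2B\kappa=0$. By (F3), $X=0$, and so
$\kappa=0$.
\end{proof}

\section{Analysis on Hyperbolic Space}\label{sec:hyp}

In this section we introduce the quadratic form that governs the second variation
of the kernel, and we evaluate it on the half-space $\H$ with metric
$\breve g=\rho^{-2}(d\rho^2+|dx|^2)$.

On any manifold, the first variation of the action $-\int(R_g+n(n-1))\,dV_g$ in the
direction $u_0$ is $\int\langle u_0,T_gE(g)\rangle_g\,dV_g$. Let
$S_{j+1}(u_0,\dots,u_j)$ be obtained by differentiating this integrand with respect
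to $g$ in the directions $u_1,\dots,u_j$. The form $S_{j+1}$ is symmetric when one
argument has compact support. On $M$, on $\H$ and on the quotients of $\H$ used
below, its integrand is bounded by $C\prod_i(|u_i|+|\nabla u_i|+|\nabla^2u_i|)$. By
cutting off, $S_{j+1}$ is symmetric whenever this product is integrable. On $M$,
that is the case when the weights of the arguments add up to more than $n$. At an
Einstein metric,
\begin{equation}\label{eq:S}
\begin{aligned}
S_2(u_0,u_1)&=(u_0,TE'u_1),\\
S_3(u_0,u_1,u_2)&=(u_0,TE''(u_1,u_2))\quad\text{if }E'u_1=E'u_2=0.
\end{aligned}
\end{equation}
Given $\kappa\in C^\infty_n$ and $w\in C^\infty_{2n}$, define
\begin{equation}\label{eq:Q}
Q(u)=S_4(\kappa,\kappa,u,u)+S_3(w,u,u)-4(TF_u,GF_u),\qquad F_u=E''(\kappa,u).
\end{equation}
Since $G$ is bounded on $L^2$, the quadratic form $Q$ is bounded on $H^{2,2}_{-n}$.
On $\H$ we take $G=L^{-1}$, which is bounded from $L^2$ to $H^{2,2}$
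\cite[Chapter 5]{Lee}, and the weights refer to the half-space coordinate $\rho$.

Let $A$ be a constant trace-free symmetric tensor on $\R^n$, and put
$\breve\kappa=\rho^{n-2}A$. By \eqref{eq:radial}, the equation
$E'\breve w=-E''(\breve\kappa,\breve\kappa)$ has at most one solution
$\breve w=\rho^{2n-2}A'$ with $A'$ a constant tensor on $\R^n$; the proof below
exhibits one. Let $\breve Q$ be the form \eqref{eq:Q} associated with
$\breve\kappa$ and $\breve w$.

Let $\phi$ be the decaying solution of
\[
P\phi=0,\qquad \phi(0)=1,\qquad\text{where } P=-\vt^2+n\vt+\rho^2 .
\]
It is a multiple of $\rho^{n/2}K_{n/2}(\rho)$, with $K_{n/2}$ the modified Bessel
function. A \emph{wave packet} is a real tangential tensor
\[
U=\rho^{-2}\overline U,\qquad
\overline U=\int_{\R^n}e^{ix\cdot\xi}\phi(\rho|\xi|)\,e(\xi)\,d\xi,
\]
where $e$ is smooth with compact support in $\R^n\setminus0$, and $e(\xi)$ is
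symmetric, trace-free and transverse to $\xi$. Such a $U$ is transverse and
traceless, and $E'U=\frac12LU=0$. Write $\langle x,\rho\rangle=1+|x|+\rho$. For all
$N$ and all $(j,\alpha)\neq0$,
\begin{equation}\label{eq:packet}
|\overline U|\le C\langle x,\rho\rangle^{-N},\qquad
|\vt^j(\rho\partial_x)^\alpha\overline U|\le C\rho\,\langle x,\rho\rangle^{-N}.
\end{equation}

\begin{proposition}\label{prop:model}
If $\breve Q(U)=0$ for every wave packet $U$, then $A=0$.
\end{proposition}

\begin{proof}
Suppose $A\neq0$. Rotate so that $A=\operatorname{diag}(k_1,\dots,k_n)$.

\emph{Step 1: a family of backgrounds.} Put $\mu=n|A|^2/(16(n-1))$ and
\[
W=\rho^{-n}-t^2\mu\rho^n,\qquad
a_i=W^{1/n}\exp\Big(\frac{k_i}{2\sqrt\mu}
\operatorname{artanh}(t\sqrt\mu\,\rho^n)\Big).
\]
Consider the classical Kasner-type metrics
$g_t=\rho^{-2}d\rho^2+\sum a_i^2(dx^i)^2$. The functions $H_i=-\vt\log a_i$ satisfy
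$WH_i=-\frac1n\vt W-\frac n2tk_i$, and we have $\vt^2W=n^2W$ and
$(\vt W)^2=n^2W^2+4n^2t^2\mu$. From these one checks the Einstein equations, which
are $-\vt(WH_i)=nW$ and $\sum(H_i^2-\vt H_i)=n$. The metric $g_t$ is defined only
where $|t|\sqrt\mu\rho^n<1$, but we use only its $t$-derivatives at $t=0$, which
are defined everywhere. The first is $\breve\kappa$. The second is $\rho^{2n-2}$
times a constant tensor, and so it is $\breve w$.

\emph{Step 2: a single mode.} Let $e_0=dx^2\otimes dx^3+dx^3\otimes dx^2$, and
consider $u=a_2a_3f(\rho,x^1)e_0$. The reflections in $x^2$ and $x^3$ show that $u$
is transverse and traceless for $g_t$, and that $L_{g_t}u$ has the same form. Since
$a_2a_3e_0$ is parallel in the $\rho$ and $x^1$ directions,
\[
2E'_{g_t}u=a_2a_3(\nabla^*\nabla f+vf)e_0
\]
for some function $v(\rho)$. The Lie derivative of $g_t$ along $x^3\partial_2$ is a
solution of this form, with $f=a_2/a_3$, and $\log(a_2/a_3)$ is harmonic. Therefore
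$v=(\vt\log(a_2/a_3))^2=n^2t^2(k_2-k_3)^2/(4W^2)$. For $f=y(\rho)\cos x^1$ we get
\[
2E'_{g_t}u=a_2a_3W^{-1}(P_ty)\cos x^1\,e_0,\qquad P_t=-\vt W\vt+Wa_1^{-2}+Wv .
\]
The expansion in $t$ is $P_t=\rho^{-n}P-tk_1\rho^2+t^2P^{(2)}+O(t^3)$, where
\[
P^{(2)}=\mu\,\vt\rho^n\vt+\Big(\frac{k_1^2}2-\frac{n-2}n\mu\Big)\rho^{n+2}
+\frac{n^2}4(k_2-k_3)^2\rho^n.
\]
By variation of parameters, $P\zeta=\rho^{n+2}\phi$ has a unique solution that is
$O(\rho^n)$ at $0$ and decays exponentially at infinity. Put
\[
u_t=a_2a_3(\phi+tk_1\zeta)\cos x^1\,e_0=U_0+tU_1+\tfrac12t^2U_2+O(t^3).
\]
Then $E'_{g_t}u_t=O(t^2)$. In particular, $LU_1=2E'U_1=-2F_{U_0}$. The tensors
$U_0,U_1,U_2$ decay exponentially as $\rho\to\infty$. As $\rho\to0$, their norms are
$O(1)$, $O(\rho^n)$ and $O(\rho^{2n})$ respectively.

Let $\bar S_j$ denote the forms on $(\R/2\pi\mathbb Z)^n\times(0,\infty)$, divided by
$(2\pi)^n$. Define
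\[
I=\bar S_4(\breve\kappa,\breve\kappa,U_0,U_0)+\bar S_3(\breve w,U_0,U_0)
+2\bar S_3(U_1,\breve\kappa,U_0).
\]
By symmetry, $\bar S_2(U_0,U_2)=\bar S_2(U_2,U_0)=0$. So $I$ is the second
$t$-derivative of $\bar S_2^{\,g_t}(U_0,u_t)$ at $t=0$, taken under the integral
sign. Since $\cos^2x^1$ has mean $\frac12$,
\begin{equation}\label{eq:I}
I=\int_0^\infty\phi\,\big(P^{(2)}\phi-k_1^2\rho^2\zeta\big)\frac{d\rho}\rho
=c_1|A|^2+c_2k_1^2+c_3(k_2-k_3)^2.
\end{equation}
The constants depend only on $n$:
\begin{gather*}
c_1=-\frac n{16(n-1)}\int_0^\infty\rho^{n+1}
\Big(\phi'^2+\frac{n-2}n\phi^2\Big)d\rho,\\
c_2=\int_0^\infty\Big(\frac12\rho^{n+1}\phi^2-\rho\,\phi\,\zeta\Big)d\rho,\qquad
c_3=\frac{n^2}4\int_0^\infty\rho^{n-1}\phi^2\,d\rho>0.
\end{gather*}

\emph{Step 3: $I=0$.} Choose a real Schwartz function $\eta$ on $\R^n$ with unit
$L^2$ norm and compactly supported Fourier transform. Put
$\eta_R(x)=R^{-n/2}\eta(x/R)$, and write
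$\eta_R\cos x^1=\int e^{ix\cdot\xi}b_R(\xi)\,d\xi$. The support of $b_R$ shrinks to
$\pm(1,0,\dots,0)$ as $R\to\infty$. Let $U^R$ be the wave packet for which $e(\xi)$
is $b_R(\xi)$ times the orthogonal projection of $e_0$ onto the trace-free tensors
transverse to $\xi$. By Plancherel's theorem, $U^R$ is bounded in $H^{2,2}_{-n}$ and
$U^R-\eta_RU_0\to0$ there. Hence $\breve Q(\eta_RU_0)\to0$.

Terms in which a derivative falls on $\eta_R$ gain a factor $1/R$. Consequently, in
$L^2$,
\[
F_{\eta_RU_0}=\eta_RF_{U_0}+o(1),\qquad L(\eta_RU_1)=-2\eta_RF_{U_0}+o(1),
\]
and so $-2GF_{\eta_RU_0}=\eta_RU_1+o(1)$. Integration of a periodic function against
$\eta_R^2$ converges to its mean. It follows that $\breve Q(\eta_RU_0)\to I$, and
therefore $I=0$.

\emph{Step 4: conclusion.} The same argument applies after permuting the
coordinates. Thus, for all distinct $i,j,l$,
\begin{equation}\label{eq:ijl}
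c_1|A|^2+c_2k_i^2+c_3(k_j-k_l)^2=0 .
\end{equation}
Suppose $n\ge4$, and fix $i$. Since $c_3>0$, the numbers $k_j$ with $j\ne i$ are
pairwise equidistant. There are at least three of them, so they are equal. As $i$ is
arbitrary and $\tr A=0$, we get $A=0$, a contradiction.

Suppose $n=3$. Then
\[
\phi=(1+\rho)e^{-\rho},\qquad \zeta=\tfrac18(\rho^5+3\rho^4+3\rho^3)e^{-\rho}.
\]
Using $\int_0^\infty\rho^je^{-2\rho}d\rho=j!/2^{j+1}$, we find
\[
\int\rho^2\phi^2=\frac74,\quad\int\rho^4\phi^2=\frac{81}8,\quad
\int\rho^4\phi'^2=\frac{45}8,\quad\int\rho\,\phi\,\zeta=\frac{891}{128}.
\]
So $c_1=-\frac{27}{32}$, $c_2=-\frac{243}{128}$ and $c_3=\frac{63}{16}$. Sum
\eqref{eq:ijl} over the three choices of $i$, and use
$\sum_{j<l}(k_j-k_l)^2=3|A|^2$. The result is
\[
0=(3c_1+c_2+3c_3)|A|^2=\tfrac{945}{128}|A|^2,
\]
which is again a contradiction.
\end{proof}

\section{Persistent Kernels}\label{sec:persist}

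We return to a Poincar\'e--Einstein metric $g$ on $M$ in normal form. Say that $K$
\emph{persists} along an infinitesimal deformation $u$ if there is
$\ddot g\in C^{2,0}_0$, and for each $\kappa\in K$ there are
$\dot\kappa,\ddot\kappa\in C^{2,0}_{n-1}$, such that
\[
g_s=g+su+\tfrac12s^2\ddot g,\qquad
\kappa_s=\kappa+s\dot\kappa+\tfrac12s^2\ddot\kappa
\]
satisfy $E(g_s)=O(s^3)$ and $E'_{g_s}\kappa_s=O(s^3)$ at every point. The goal of
this section is the following statement.

\begin{proposition}\label{prop:persist}
If $K$ persists along every infinitesimal deformation, then $K=0$.
\end{proposition}

The first lemma extracts the consequences of persistence.

\begin{lemma}\label{lem:Qzero}
Suppose $K$ persists along every infinitesimal deformation, and let $\kappa\in K$.
There is a solution $w\in\chi\rho^{2n-2}w_{2n}+\A^{2n+1/2}$ of
$E'w=-E''(\kappa,\kappa)$, with $w_{2n}$ a smooth tensor on $\dm$, such that the form
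\eqref{eq:Q} vanishes on all infinitesimal deformations.
\end{lemma}

\begin{proof}
Let $u$ be an infinitesimal deformation with boundary value $\hat q$. The first-order
part of persistence is $E'\dot\kappa=-F_u$. Pairing with $\kappa'\in K$ gives
\begin{equation}\label{eq:first}
S_3(\kappa',\kappa,u)=-S_2(\kappa',\dot\kappa)=-S_2(\dot\kappa,\kappa')=0.
\end{equation}
Thus $F_u\perp K$.

We may take $u=\kappa$, which has boundary value zero. So
$\Theta=E''(\kappa,\kappa)\in\A^{2n}$ is orthogonal to $K$, and $B\Theta=0$. By
\eqref{eq:solve}, $z=-2G\Theta$ satisfies $Bz=0$ and $E'z=-\Theta$. For general $u$,
Lemma \ref{lem:green} and \eqref{eq:first} now give
\[
-\frac n2\int_\dm\langle\hat q,\hat z\rangle=(u,T\Theta)=S_3(u,\kappa,\kappa)=0.
\]
By Lemma \ref{lem:green}, $\hat q$ can be any smooth tensor orthogonal to the
finite-dimensional space $\{\hat\kappa':\kappa'\in K\}$. Hence $\hat z=\hat\kappa'$
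for some $\kappa'\in K$. Then $z-\kappa'\in\A^{n+1/2}$. Lemma \ref{lem:expansion}
shows that $\Theta$ has the form required in Lemma \ref{lem:radial}, and that lemma
produces $w=z-\kappa'-\delta^*X$.

Next, differentiate the integrand of $S_2^{\,g_s}(\kappa,\kappa_s)$ twice at $s=0$.
Persistence gives
\[
S_2(\kappa,\ddot\kappa)+2S_3(\kappa,\dot\kappa,u)+S_3(\kappa,\kappa,\ddot g)
+S_4(\kappa,\kappa,u,u)=0.
\]
In each form here and below, the weights add up to at least $2n-2>n$, so symmetry
applies. The first term is zero. For the second, put $v=-2GF_u\in C^\infty_{n-1}$. By
\eqref{eq:solve}, $E'v=-F_u=E'\dot\kappa$, and so
\[
S_3(\dot\kappa,\kappa,u)=-S_2(\dot\kappa,v)=-S_2(v,\dot\kappa)=(v,TF_u)
=-2(TF_u,GF_u).
\]
For the third, $E'\ddot g=-E''(u,u)$ gives
\[
S_3(\ddot g,\kappa,\kappa)=-S_2(\ddot g,w)=-S_2(w,\ddot g)=S_3(w,u,u).
\]
Together these say that $Q(u)=0$.
\end{proof}

Fix $x_0\in\dm$, and choose coordinates $x$ centered at $x_0$ with
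$\hat g_{ij}(x_0)=\delta_{ij}$. Let $D_\eps(x,\rho)=(\eps x,\eps\rho)$. For a wave
packet $U$, put $U_\eps=\chi_0\,(D_\eps^{-1})^*U$, where $\chi_0$ is a fixed cutoff
function on $\Mbar$ that is supported in the chart and equals $1$ near $x_0$. Scaling
gives $\|U_\eps\|_{H^{2,2}_{-n}}=O(\eps^n)$.

\begin{lemma}\label{lem:approx}
There are infinitesimal deformations $u_\eps$ with
$\|u_\eps-U_\eps\|_{H^{2,2}_{-n}}=O(\eps^{n+1/2})$.
\end{lemma}

\begin{proof}
For a tangential tensor $\rho^{-2}\bar u$, the components of $E'(\rho^{-2}\bar u)$
have the form $\sum b_{j\alpha}\vt^j(\rho\partial_x)^\alpha\bar u$, with
$b_{00}\in\A^1$. Each $b_{j\alpha}$ differs from its hyperbolic counterpart by
$O(|x|+\rho)$, and the same bound holds after applying $\vt$ and $\rho\partial_x$.
Since $U$ solves the hyperbolic equation, \eqref{eq:packet} gives
\begin{equation}\label{eq:err}
|\nabla^jE'U_\eps|\le C_{j,N}\,\rho\,\langle x/\eps,\rho/\eps\rangle^{-N}
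\end{equation}
for all $j$ and $N$. The terms involving derivatives of $\chi_0$ are
$O(\rho\,\eps^N)$ and obey the same bound.

Let $\kappa^1,\dots,\kappa^k$ be a basis of $K$. By \eqref{eq:err},
$(E'U_\eps,\kappa^i)=O(\eps^{n+1})$. By Theorem \ref{thm:uc} and Lemma
\ref{lem:green}, there are fixed tensors $q_i=\chi\rho^{-2}\hat q_i$ with
$(E'q_i,\kappa^j)=\delta_{ij}$. So there are constants $c^i=O(\eps^{n+1})$ such that
$f_\eps=E'(U_\eps+\sum c^iq_i)$ is orthogonal to $K$. Moreover $Bf_\eps=0$ and
$f_\eps\in C^\infty_1$. By \eqref{eq:solve},
\[
u_\eps=U_\eps+\sum c^iq_i-2Gf_\eps
\]
is an infinitesimal deformation. Each $q_i$ lies in $H^{2,2}_{-n}$, so it remains to
estimate $Gf_\eps$.

The weight $-n$ is outside the Fredholm range for $p=2$, so we use an exponent close
to $1$. Put $\sigma=\frac12-n$ and choose $1<p<n/(n-\frac12)$. Then
$0<\sigma+n/p<\frac12$, so (F1) applies, and $E'q_i\in H^{m,p}_\sigma$ for every $m$.
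Integrating \eqref{eq:err} gives
\[
\|f_\eps\|_{H^{m,p}_\sigma}=O(\eps^{1-\sigma})=O(\eps^{n+1/2}).
\]
The same bound therefore holds for $Gf_\eps$. For large $m$, the Sobolev embedding
\cite[Lemma 3.6]{Lee} gives
$H^{m,p}_\sigma\subset H^{2,2}_\sigma\subset H^{2,2}_{-n}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:persist}]
Suppose $0\ne\kappa\in K$. By Theorem \ref{thm:uc}, we can choose $x_0$ with
$A=\hat\kappa(x_0)\ne0$. Let $w$ be given by Lemma \ref{lem:Qzero}, and let $U$ be any
wave packet. The form $Q$ is bounded on $H^{2,2}_{-n}$, and $Q(u_\eps)=0$. So Lemma
\ref{lem:approx} gives
\begin{equation}\label{eq:small}
Q(U_\eps)=O(\eps^{2n+1/2}).
\end{equation}

As $\eps\to0$, we have, smoothly on compact subsets of $\H$,
\[
D_\eps^*g\to\breve g,\qquad \eps^{-n}D_\eps^*\kappa\to\rho^{n-2}A=\breve\kappa,
\qquad\eps^{-2n}D_\eps^*w\to\rho^{2n-2}w_{2n}(x_0).
\]
The last limit solves the equation defining $\breve w$, so it equals $\breve w$. The
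rescaled $\kappa$ and $w$, with their covariant derivatives, are uniformly
$O(\rho^n)$ and $O(\rho^{2n})$. By dominated convergence, the first two terms of
$\eps^{-2n}Q(U_\eps)$ tend to those of $\breve Q(U)$. Likewise, if
$F_\eps=\eps^{-n}E''(\kappa,U_\eps)$, then $D_\eps^*F_\eps$ converges in $L^2$ to
$\breve F=E''(\breve\kappa,U)$.

For the third term, fix $\eta>0$. Choose a smooth compactly supported tensor $V$ on
$\H$ with $\|LV-\breve F\|_{L^2}<\eta$, so that
$\|V-L^{-1}\breve F\|_{L^2}\le C\eta$. Put $V_\eps=(D_\eps^{-1})^*V$. Then
$\limsup\|LV_\eps-F_\eps\|_{L^2}\le\eta$. We have $GLV_\eps=V_\eps-\Pi V_\eps$, and
$\Pi V_\eps\to0$ because the support of $V_\eps$ leaves every compact set. Hence
$\limsup\|GF_\eps-V_\eps\|_{L^2}\le C\eta$. Since $\eta$ is arbitrary,
$(TF_\eps,GF_\eps)\to(T\breve F,L^{-1}\breve F)$.

Thus $\eps^{-2n}Q(U_\eps)\to\breve Q(U)$, and \eqref{eq:small} shows that
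$\breve Q(U)=0$. By Proposition \ref{prop:model}, $A=0$, a contradiction.
\end{proof}

\section{Einstein Metrics}\label{sec:ein}

We now construct an analytic family of Einstein metrics through $h$, and apply
Proposition \ref{prop:persist} at a member whose kernel is as small as possible. The
construction adapts those of \cite{B1,Lee,A2}.

Let $h=\rho^{-2}(d\rho^2+h_\rho)$ be as in Theorem \ref{thm:main}. Put
$\sigma=n-1+\beta$ and $m=n+4$, and let $\mathcal X$ be the space of $C^{m+n+2}$
symmetric $2$-tensors on $\dm$. The formal theory \cite[Chapter 4]{FG2} provides a
polynomial $J_\rho(\hat g)=\hat g+O(\rho^2)$ of degree less than $n$ in $\rho$, such
that
\[
\big|E\big(\rho^{-2}(d\rho^2+J_\rho(\hat g))\big)\big|=O(\rho^n).
\]
Its coefficients are universal polynomials in $\hat g^{-1}$ and in the derivatives of
$\hat g$ of order less than $n$. Moreover
$\rho^{-2}(h_\rho-J_\rho(\hat h))\in\A^\sigma$. For $\hat g$ near $\hat h$ in
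$\mathcal X$ and small $r\in C^{m,\beta}_\sigma$, define
\begin{gather*}
\Psi(\hat g)=h+\chi\rho^{-2}\big(J_\rho(\hat g)-J_\rho(\hat h)\big),\\
\Phi(\hat g,r)=E(g)+\delta_g^*B_hr,\qquad\text{where } g=\Psi(\hat g)+r.
\end{gather*}
Near $\dm$, the metric $g$ differs from $\rho^{-2}(d\rho^2+J_\rho(\hat g))$ by an
element of $C^{m,\beta}_\sigma$. The value of $E$ on the latter metric has components
equal to $\rho^n$ times rational functions of $\rho$ and the jets of $\hat g$. Thus
$\Phi$ is a real-analytic map into $C^{m-2,\beta}_\sigma$. Its derivative at
$(\hat h,0)$ is
\[
(\hat q,r)\mapsto E'(D\Psi\,\hat q)+\tfrac12Lr .
\]

Let $\kappa^1,\dots,\kappa^k$ be a basis of $K(h)$, and let $\Pi$ be the projection
onto $K(h)$. By Theorem \ref{thm:uc}, there are smooth $\hat q_i$ with
$\int_\dm\langle\hat q_i,\hat\kappa^j\rangle=\delta_{ij}$. For
$p=(\hat q,\tau)\in\mathcal X\times K(h)$, consider the equations
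\begin{equation}\label{eq:chart}
\Phi\Big(\hat h+\hat q+\sum a^i\hat q_i,\ r\Big)=0,\qquad\Pi r=\tau
\end{equation}
for $(a,r)\in\R^k\times C^{m,\beta}_\sigma$. By (F1) and Lemma \ref{lem:green}, their
derivative in $(a,r)$ at the origin is an isomorphism. The same is true with the
weight $\frac12$ in place of $\sigma$. The analytic implicit function theorem gives a
solution $(a(p),r(p))$ on a ball $\mathcal U$ about the origin. Let $g(p)$ be the
corresponding metric. Shrink $\mathcal U$ so that at each of its points:
\begin{itemize}
\item[(i)] the Ricci curvature of $g(p)$ is negative;
\item[(ii)] the derivative of \eqref{eq:chart} in $(a,r)$ is injective on
$\R^k\times C^{m,\beta}_{1/2}$;
\item[(iii)] $B_h\delta_{g(p)}^*\colon C^{2,\beta}_{1/2}\to C^{0,\beta}_{1/2}$ is an
isomorphism, and this operator and the equation for $r$ are uniformly elliptic.
\end{itemize}
Condition (iii) holds near the origin by \eqref{eq:ids} and (F3).

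Applying $B_{g(p)}$ to \eqref{eq:chart} gives $(\nabla^*\nabla-Rc)B_hr=0$. Since
$B_hr$ decays, (i) and the maximum principle imply $B_hr=0$. Hence $g(p)$ is Einstein.
By \cite[Lemma 3.7]{Lee}, multiplication by $\rho^2$ maps $C^{m,\beta}_\sigma$
continuously into $C^{n-1,\beta}(\Mbar)$. So $g(p)$ is Poincar\'e--Einstein, and
$\rho^2g(p)$ depends analytically on $p$ in $C^{n-1,\beta}(\Mbar)$.

Call $p=(\hat q,\tau)$ \emph{smooth} if $\hat q$ is smooth. In that case $g(p)$ has
smooth conformal infinity, and $r(p)\in C^\infty_\sigma$ by interior elliptic
estimates. By (F1), the operator
\begin{equation}\label{eq:Lp}
L_{g(p)}\colon C^{m,\beta}_\sigma\to C^{m-2,\beta}_\sigma
\end{equation}
is then Fredholm of index zero, with kernel $K(g(p))$. It depends analytically on $p$.

\begin{lemma}\label{lem:exists}
There is a smooth $p\in\mathcal U$ such that $g(p)$ is nondegenerate.
\end{lemma}

\begin{proof}
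Choose $p$ to minimize $\dim K(g(p))$ among the smooth points of $\mathcal U$. Put
$g=g(p)$, and let $\hat g$ be its boundary metric. Consider the $C^{1,3/4}$
diffeomorphism that puts $g$ in normal form with boundary metric $\hat g$. Along
$\dm$, we have $\rho^2g=d\rho^2+\hat g$ both before and after applying it, so its
differential there is the identity. It therefore changes neither the weighted spaces
nor the notion of boundary value. By Proposition \ref{prop:persist}, it suffices to
show that $K(g)$ persists along every infinitesimal deformation $u$ of $g$.

Let $\hat q'$ be the boundary value of $u$. Then
$u-D\Psi\,\hat q'\in C^\infty_{1/2}$. By (iii) and elliptic regularity, there is
$X\in C^\infty_{1/2}$ such that
\[
r'=u-D\Psi\,\hat q'+\delta_g^*X
\]
satisfies $B_hr'=0$. It follows that $D\Phi(\hat q',r')=E'_g(u+\delta_g^*X)=0$. Put
$p'=(\hat q',\Pi r')$ and $g_s=g(p+sp')$. Differentiating \eqref{eq:chart} and using
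(ii), we see that the derivative of $(a,r)$ at $s=0$ is $(0,r')$. Thus $g_s$ has
initial velocity $u+\delta_g^*X$.

The points $p+sp'$ are smooth, so $\dim K(g_s)\ge\dim K(g)$ by the choice of $p$. For
small $s$, the reverse inequality holds by upper semicontinuity for the Fredholm
family \eqref{eq:Lp}. The kernels thus form a smooth vector bundle, and each
$\kappa\in K(g)$ extends to a smooth curve $\kappa_s\in C^{m,\beta}_\sigma$ with
$\kappa_s\in K(g_s)$. In particular, $E'_{g_s}\kappa_s=0$.

Pull back $g_s$ and $\kappa_s$ by the time-$s$ flow of $-\frac12X$. This preserves both
equations and changes the initial velocity to $u$. Since $X$ is bounded with all its
derivatives, the first two $s$-derivatives of the pullbacks at $s=0$ lie in
$C^{2,0}_0$ and $C^{2,0}_{n-1}$ respectively. Hence $K(g)$ persists along $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:open}]
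Take $p=(\hat q,\tau)$ from Lemma \ref{lem:exists}, and put $g_s=g(sp)$. This family is
defined for $s$ in an open interval containing $[-1,1]$, and its boundary metrics are
\[
\hat g_s=\hat h+s\hat q+\sum a^i(sp)\hat q_i .
\]
So (a) holds. The operators \eqref{eq:Lp} along this curve form an analytic Fredholm
family, which is invertible at $s=1$. By the analytic Fredholm theorem, it is
invertible outside a discrete set of values of $s$. This proves (b) for sufficiently
small $s_0$. Part (c) follows by applying \cite[Theorem A]{Lee} to $g_s$.

For the corollary, let $\hat h$ be a smooth metric with a filling, and put the filling
in normal form. By (a), $\hat g_s\to\hat h$ in $C^\infty$. By (c), each $\hat g_s$ with
$s\ne0$ is an interior point of the set of fillable metrics.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} Z. An and L.-H. Huang, \emph{Local structure theory of Einstein manifolds
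with boundary}, arXiv:2405.17577.
\bibitem{A1} M. T. Anderson, \emph{Einstein metrics with prescribed conformal infinity
on 4-manifolds}, Geom. Funct. Anal. \textbf{18} (2008); arXiv:math/0105243.
\bibitem{A2} M. T. Anderson, \emph{On the structure of conformally compact Einstein
metrics}, Calc. Var. Partial Differential Equations \textbf{39} (2010);
arXiv:math/0402198.
\bibitem{BL} E. Bahuaud and J. M. Lee, \emph{Low regularity Poincar\'e--Einstein
metrics}, arXiv:1701.01481.
\bibitem{B1} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques},
Ast\'erisque \textbf{265} (2000).
\bibitem{B2} O. Biquard, \emph{Continuation unique \`a partir de l'infini conforme pour
les m\'etriques d'Einstein}, Math. Res. Lett. \textbf{15} (2008); arXiv:0708.4346.
\bibitem{CDK} P. T. Chru\'sciel, E. Delay and P. Klinger, \emph{On non-degeneracy of
Riemannian Schwarzschild-anti de Sitter metrics}, arXiv:1710.07597.
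\bibitem{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee and D. N. Skinner,
\emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential
Geom. \textbf{69} (2005), 111--136.
\bibitem{Delay} E. Delay, \emph{Symmetry breaking Poincar\'e--Einstein metrics and
non-extendable boundary Killing fields}, arXiv:2611.30754.
\bibitem{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian
geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 249--260.
\bibitem{FG1} C. Fefferman and C. R. Graham, \emph{Conformal invariants},
Ast\'erisque, hors s\'erie (1985), 95--116.
\bibitem{FG2} C. Fefferman and C. R. Graham, \emph{The ambient metric}, Ann. of Math.
Stud. \textbf{178}, Princeton University Press, 2012.
\bibitem{Fine} J. Fine, \emph{Non-degeneracy of Poincar\'e--Einstein four-manifolds
satisfying a chiral curvature inequality}, arXiv:2212.00526.
\bibitem{GSWW} G. J. Galloway, K. Schleich, D. M. Witt and E. Woolgar,
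\emph{Topological censorship and higher genus black holes}, Phys. Rev. D \textbf{60}
(1999), 104039.
\bibitem{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed
conformal infinity on the ball}, Adv. Math. \textbf{87} (1991), 186--225.
\bibitem{Klinger} P. Klinger, \emph{Non-degeneracy of Riemannian Schwarzschild-anti de
Sitter metrics: Birkhoff-type results in linearized gravity}, arXiv:1806.05023.
\bibitem{Lee} J. M. Lee, \emph{Fredholm operators and Einstein metrics on conformally
compact manifolds}, Mem. Amer. Math. Soc. \textbf{183} (2006), no. 864.
\bibitem{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e--Einstein
Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.
\bibitem{Nomizu} K. Nomizu, \emph{On local and global existence of Killing vector
fields}, Ann. of Math. \textbf{72} (1960), 105--120.
\bibitem{WY} E. Witten and S.-T. Yau, \emph{Connectedness of the boundary in the
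AdS/CFT correspondence}, Adv. Theor. Math. Phys. \textbf{3} (1999), 1635--1655.
\end{thebibliography}
\end{document}
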